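\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb C}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Pp}{\mathcal P}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Infinite sets of pencils come from surfaces or from elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all but finitely many fibrations of a projective variety onto curves come from finitely many surfaces and finitely many quotients $E^m/G$, where $E$ is an elliptic curve and $G$ is cyclic of order $1,2,3,4$ or $6$. There is no hypothesis on the genus of the base or on multiple fibers. We deduce that a smooth projective variety of dimension $\geq3$ with a primitive endomorphism and a fibration onto a curve is birational to a torus quotient.
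\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\Cc$ throughout.

A \emph{pencil} on a normal variety $X$ is a surjective morphism $f:X\to C$ with connected fibers onto a smooth projective curve, taken up to isomorphism of $C$. In particular, a pencil has no base points. The finiteness theorem of de Franchis and Severi leads to the following question.

\begin{ques}\label{ques}
How can a projective variety carry infinitely many pencils?
\end{ques}

The answer is classical when the base has positive genus. There are only finitely many pencils of genus $\geq2$ (see \cite{HS83}), and they can be read off from the cohomology ring \cite{Cat91}. Pencils of genus one are given by elliptic quotients of the Albanese variety. When the base is $\mathbb P^1$, finiteness is known for pencils with enough multiple fibers: see \cite{Del08} for hyperbolic orbifold bases, and \cite{BJR26} for maps of general type in the sense of Campana.

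These results use differential forms or a fundamental group supplied by the base, and an arbitrary rational pencil supplies neither. Finiteness does fail for rational pencils. The blow-up of $\mathbb P^2$ at nine very general points has infinitely many, and so does $E^3/\{\pm1\}$ for any elliptic curve $E$. We know of no earlier answer to Question \ref{ques} for arbitrary rational pencils, even on threefolds.

\medskip

\noindent\textbf{Main theorems.} We prove that these two examples are typical. Let $E$ be an elliptic curve and let $G\subset\Aut(E,0)$ be a subgroup, so that $G$ is cyclic of order $1,2,3,4$ or $6$. Let $G$ act diagonally on $E^m$. An integral linear form $\ell:E^m\to E$ induces a morphism $\bar\ell:E^m/G\to E/G$. Given a morphism $\varphi:X\to E^m/G$, we call a pencil \emph{$\varphi$-linear} if it is the Stein factorization of $\bar\ell\circ\varphi$ for some $\ell$.

\begin{thm}\label{thm: main}
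Let $X$ be a normal projective variety or, more generally, a normal irreducible compact complex space. Then there exist
\begin{enumerate}
\item finitely many morphisms $\pi_i:X\to S_i$ onto normal projective varieties of dimension $\leq2$, and
\item finitely many morphisms $\varphi_j:X\to E_j^{m_j}/G_j$ with images of dimension $\geq3$,
\end{enumerate}
such that every pencil on $X$ factors through some $\pi_i$ or is $\varphi_j$-linear for some $j$.
\end{thm}

\begin{cor}\label{cor: independent}
If $X$ has infinitely many pencils, no three of which factor through a common surface, then $X$ has a morphism to some $E^m/G$ with image of dimension $\geq3$.
\end{cor}

Our second result concerns dynamics. We call a surjective endomorphism $g$ of $X$ \emph{primitive} if no iterate of $g$ descends along a dominant rational map $X\dashrightarrow B$ with $0<\dim B<\dim X$.

\begin{thm}\label{thm: dynamics}
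Let $X$ be a smooth projective variety of dimension $n\geq3$ with a primitive surjective endomorphism $g$. If $X$ has a pencil, then $X$ is birational to $A/G$, where $A$ is isogenous to the $n$-th power of an elliptic curve and $G$ is a cyclic group of order $1,2,3,4$ or $6$ acting by scalars on $\operatorname{Lie}A$. Moreover, an iterate of $g$ is induced by an affine endomorphism of $A$.
\end{thm}

Both theorems follow from a statement about irreducible families of pencils. For a set $\Pp$ of pencils, let $\Sigma(\Pp)\subset N^1(X)_\Cc$ be the Zariski closure of the union of the lines spanned by their fiber classes. Let $X\to X_\Pp$ be the contraction that they generate (Lemma \ref{lem: XP}).

\begin{thm}\label{thm: irreducible}
Let $\Pp$ be a set of pencils on a smooth projective variety $X$ such that $\Sigma(\Pp)$ is irreducible and $\dim X_\Pp\geq3$. Then there are a morphism $\varphi:X\to E^m/G$ with Stein factorization $X\to X_\Pp$ and a closed cone $\Sigma_0\subsetneq\Sigma(\Pp)$ such that every member of $\Pp$ whose class is not in $\Sigma_0$ is $\varphi$-linear.
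\end{thm}

A fiber class has numerical dimension one, so every class in $\Sigma(\Pp)$ has square zero. We expand this identity along an arc through one fiber class. The terms of order at most four produce an elliptic curve over the function field of the base. A second pencil then shows that this curve is isotrivial. We use three tools:
\begin{itemize}
\item[(i)] Restriction of a square-zero class to each component of a divisor, combined with the Hodge index theorem. Arguments of this kind appear for nef divisors of numerical dimension one in \cite[Theorem 6.1]{LP18} and \cite[Section 2.6]{LX25}. Our classes need not be nef.
\item[(ii)] N\'eron--Tate heights over function fields.
\item[(iii)] Holomorphic one-forms with vanishing wedge products, as in the Castelnuovo--de Franchis theorem (cf. \cite{Cat91}).
\end{itemize}

\section{Preliminaries}

\subsection{Pencils}

\begin{lem}\label{lem: XP}
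Let $\Pp$ be a nonempty set of pencils on a normal irreducible compact complex space $X$. There are finitely many members of $\Pp$ such that every member of $\Pp$ factors through the Stein factorization $X\to X_\Pp$ of their product. The space $X_\Pp$ is normal and projective. If $\dim X_\Pp\geq3$, then for any distinct $f,f_1\in\Pp$ there is $f_2\in\Pp$ such that $(f,f_1,f_2)$ has three-dimensional image.
\end{lem}
\begin{proof}
The sets $X\times_CX$ are analytic in the compact space $X\times X$, so their intersection equals that of finitely many of them. This gives the first assertion. The space $X_\Pp$ is finite over a product of curves, hence projective. Finally, $(f,f_1)$ has two-dimensional image. If no $f_2$ existed, then $\Cc(X_\Pp)$ would be algebraic over the function field of this image.
\end{proof}

Until the end of Section \ref{sec: irreducible}, $X$ is smooth and projective of dimension $n\geq3$, $H$ is a very ample divisor, and $N:=N^1(X)_\Rr$. For $D,D',D''\in N$ we write
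$$DD'D'':=D\cdot D'\cdot D''\cdot H^{n-3},$$
and we regard $DD'$ as an element of $N^*$. The fiber classes of pencils $f,f_1,\dots$ are denoted by $F,F_1,\dots$. Thus $F^2=0$, and $FF_1F_2>0$ if and only if $(f,f_1,f_2)$ has three-dimensional image.

We use the Hodge index theorem in the following form \cite[Appendix B]{Kle05}. On an integral projective variety $W$ of dimension $\geq2$ with an ample class $H$, the form $(e,e')=e\cdot e'\cdot H^{\dim W-2}$ on $N^1(W)_\Rr$ has signature $(1,\rho(W)-1)$. So $H^\perp$ is negative definite, and:
\begin{itemize}
\item If $e\neq0$ is isotropic and $(e,e')=0$, then $(e',e')\leq0$, with equality only if $e'\in\Rr e$.
\item If $e,e'$ are isotropic and $(e,H)$, $(e',H)$ have the same sign, then $(e,e')\geq0$.
\end{itemize}

\subsection{Flat and vertical classes}

Fix a pencil $f:X\to C$. Put $k:=\Cc(C)$, and let $Y_k$ be the generic fiber and $Y$ a general closed fiber. Let $r:N\to N^1(Y)_\Rr$ be the restriction, and denote the Hodge index form of $Y$ by a dot. Then $FDD'=r(D)\cdot r(D')$, and the form is nondegenerate on $r(N)$. Hence
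$$K:=\ker r=\{D\in N\mid FD=0\}.$$
For $e\in r(N)$, we denote the functional $D\mapsto e\cdot r(D)$ by $Fe$.

Let $V\subset K$ be the span of the components of fibers of $f$. Its elements are called \emph{vertical}. A class is \emph{flat} if it has degree zero on every curve contracted by $f$. Flat classes form a subspace $N^\flat\subset K$, and $\eta v=0$ for $\eta\in N^\flat$ and $v\in V$.

Let $m_W$ be the multiplicity of a fiber component $W$. Since $FW=0$, for $v=\sum c_Wm_WW$ and $D\in N$ we have Zariski's formula
\begin{equation}\label{eq: zariski}
v^2D=-\sum_{\{W,W'\}}(c_W-c_{W'})^2m_Wm_{W'}\,WW'D,
\end{equation}
where the sum is over pairs of distinct components of a common fiber.

\begin{lem}\label{lem: flat}
We have $K=N^\flat+V$ and $N^\flat\cap V=\Rr F$.
\end{lem}
\begin{proof}
By \eqref{eq: zariski}, the form $v^2H$ on $V$ is negative semidefinite with kernel $\Rr F$. This gives the second equality. It also shows that any $D\in K$ can be changed by a vertical class so that $DWH=0$ for all fiber components $W$. The Hodge index theorem on $W$ then gives $D^2W\leq0$, with equality only if $D|_W\equiv0$. For each fiber, $\sum m_WD^2W=D^2F=0$. Hence $D$ is flat.
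\end{proof}

Let $g:Y_k\to\Gamma$ be a pencil defined over $k$. Let $N_g\subset N$ be the span of the line bundles whose restrictions to $Y_k$ lie in $g^*\Pic(\Gamma)$. Then $V\subset N_g$, and $r(N_g)$ is spanned by the fiber class $e$ of $g$.

\begin{lem}\label{lem: surface}
Let $D,D'\in N_g$. Then $\eta D\in\Rr\cdot Fe$ for all $\eta\in N_g\cap N^\flat$, and $DD'\mu=0$ for all $\mu\in N^\flat$.
\end{lem}
\begin{proof}
Let $S\to C$ be a smooth projective surface with generic fiber $\Gamma$. Take a resolution $\rho:\tilde X\to X$ on which $g$ extends to a morphism $\pi:\tilde X\to S$. Then $\rho^*D=\pi^*D_S+v$, with $D_S\in N^1(S)_\Rr$ and $v$ vertical on $\tilde X$.

When $D=\eta$, the class $D_S$ has degree zero on the fibers, so by Zariski's lemma we may take it orthogonal to all fiber components. Then $v$ is flat and vertical, so $\rho^*\eta$ is a pullback from $S$ by Lemma \ref{lem: flat}.

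The product of two classes from $S$ is numerically a multiple of a general fiber of $\pi$, and this fiber defines the functional $Fe$. This proves the first assertion. The second holds because $\rho^*\mu$ is numerically trivial on that fiber and on all vertical divisors.
\end{proof}

\subsection{Heights}

For an abelian variety $A$ over $k$, all homomorphisms and N\'eron--Severi classes are taken over $k$. We write $\phi_M:A\to A^\vee$ for the homomorphism attached to a class $M$. We recall three standard facts. See \cite[Chapters 5, 11, 12]{Lan83} and \cite{Hri85,MB85} for (H1) and (H2), and \cite[Chapter 5, Section 11.6]{BL04} for (H3).
\begin{itemize}
\item[(H1)] Each $\Lambda\in\NS(A^\vee)$ defines a quadratic N\'eron--Tate height $\hat h_\Lambda:A^\vee(k)\to\Qq$. It is linear in $\Lambda$, functorial, and nonnegative for ample $\Lambda$. If $\Lambda_0$ is ample, the associated bilinear forms satisfy $\langle p,q\rangle_\Lambda=\langle p,\phi_{\Lambda_0}^{-1}\phi_\Lambda q\rangle_{\Lambda_0}$.
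\item[(H2)] Let $T\to C$ be a pencil on a smooth projective surface with generic fiber $B$, and let $\Theta$ be the theta class on $\operatorname{Jac}B$. If a $\Qq$-divisor $\eta$ on $T$ is orthogonal to all fiber components, then $\eta^2=-2\hat h_\Theta(\eta|_B)$.
\item[(H3)] The pairing $(\Lambda,M):=\frac12\operatorname{Tr}(\phi_\Lambda\phi_M)$ between $\NS(A^\vee)_\Rr$ and $\NS(A)_\Rr$ is perfect, and the two nef cones are dual. If $j:B\to A$ is a morphism from a smooth projective curve and $\Lambda_j$ is the pullback of $\Theta$ under $j^*:A^\vee\to\operatorname{Jac}B$, then $(\Lambda_j,M)=\deg j^*M$.
\end{itemize}

For $p\in A^\vee(k)_\Rr$, define $\vartheta(p)\in\NS(A)_\Rr$ by requiring $(\Lambda,\vartheta(p))=\hat h_\Lambda(p)$ for all $\Lambda$. By (H1) and (H3), $\vartheta(p)$ is nef, is quadratic in $p$, and is rational when $p$ is. For a homomorphism $u:A\to A'$ we have
\begin{equation}\label{eq: functorial}
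\vartheta(u^\vee p')=u^*\vartheta(p').
\end{equation}

Now let $A:=\Alb(Y_k)$. The Albanese torsor has finite order, so there is a $k$-morphism $a:Y_k\to A$ inducing an isogeny of Albanese varieties. For $p\in A^\vee(k)$, an extension of $a^*p$ to $X$ defines a class
$$[p]\in K/V=N^\flat/\Rr F.$$
A numerically trivial line bundle on $Y_k$ has a multiple of the form $a^*p$. Hence every real (resp. rational) flat class is $[p]$ for some $p$ in $A^\vee(k)_\Rr$ (resp. $A^\vee(k)_\Qq$).

\begin{lem}\label{lem: theta}
There is a symmetric bilinear map $\theta$ on $N^\flat/\Rr F$, with values in $r(N)$, such that
\begin{equation}\label{eq: theta}
\eta\mu=-2F\theta(\eta,\mu)\qquad(\eta,\mu\in N^\flat).
\end{equation}
In particular, a product of three flat classes is zero. Put $\theta(\eta):=\theta(\eta,\eta)$. If $\eta=[p]$ and $\mu=[q]$, then $\theta(\eta)=a^*\vartheta(p)$, and there are finitely many holomorphic one-forms $\omega_l,\nu_l$ on $Y$ such that
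\begin{equation}\label{eq: squares}
\theta(\eta+t\mu)=\sum_l\big[\,i(\omega_l+t\nu_l)\wedge\overline{(\omega_l+t\nu_l)}\,\big]\qquad(t\in\Rr).
\end{equation}
Here $\sum i\omega_l\wedge\bar\omega_l$ is the pullback of the invariant form representing $\vartheta(p)$.
\end{lem}
\begin{proof}
Let $D$ be very ample. Let $T$ be the surface cut out by a general member of $|D|$ and $n-3$ general members of $|H|$. Let $B$ be its generic fiber over $C$, and put $j:=a|_B$. By (H2) and (H3),
$$\eta^2D=-2\hat h_{\Lambda_j}(p)=-2\deg j^*\vartheta(p)=-2\,a^*\vartheta(p)\cdot r(D).$$
The class $a^*\vartheta(p)$ is defined over $k$, so it lies in $r(N)$. Linearity in $D$ and polarization give \eqref{eq: theta}.

The point $(p,q)$ of $(A\times A)^\vee$ defines a nef class on $A\times A$. On a general closed fiber, this class is represented by a semipositive invariant form $\sum i\sigma_l\wedge\bar\sigma_l$. Let $\omega_l$ and $\nu_l$ be the pullbacks to $Y$ of the two components of $\sigma_l$. Applying \eqref{eq: functorial} to $(1,t):A\to A\times A$ proves \eqref{eq: squares} for integral $t$, hence for all $t$.
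\end{proof}

\section{Arcs through one pencil}

In this section and the next, $\Pp$ is as in Theorem \ref{thm: irreducible} and $\Sigma:=\Sigma(\Pp)$. The cone $\Sigma$ is defined over $\Qq$, and $D^2=0$ for all $D\in\Sigma$. By Lemma \ref{lem: XP},
\begin{equation}\label{eq: rank}
\text{for distinct }f,f_1\in\Pp\text{ there is }f_2\in\Pp\text{ with }FF_1F_2>0.
\end{equation}
In particular, for any $f\in\Pp$, the set $r(\Sigma)$ is not contained in a line.

\begin{defn}
An \emph{admissible arc} at $f\in\Pp$ is a real analytic germ
$$\alpha(s)=F+s\beta+s^2\tau+s^3\gamma+s^4\delta+\cdots$$
in $\Sigma\cap N$ such that $\alpha$ is Zariski dense in $\Sigma$, the class $\beta$ is rational, and $r(\tau)$ and $r(\gamma)$ are linearly independent.
\end{defn}

Expanding $\alpha(s)^2=0$ gives
\begin{equation}\label{eq: expansion}
F\beta=0,\qquad\beta^2+2F\tau=0,\qquad\beta\tau+F\gamma=0,\qquad\tau^2+2\beta\gamma+2F\delta=0.
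\end{equation}
Let $J$ be the variety of $3$-jets $(\alpha,\alpha',\alpha'',\alpha''')$ of arcs in the smooth locus of $\Sigma$. It is irreducible.

\begin{lem}\label{lem: arcs}
Let $J'\subset J$ be a nonempty Zariski open set which is stable under scalar multiplication. Then $J'$ contains the jet of an admissible arc at some $f\in\Pp$.
\end{lem}
\begin{proof}
The image of $J'$ in $\Sigma$ is an open cone, so it contains the class $F$ of some $f\in\Pp$. The jets at $F$ form an affine space over $\Qq$, so $J'$ contains a rational jet at $F$. In \'etale coordinates defined over $\Qq$, represent this jet by polynomials $P_l(s)$. Choose real numbers $\lambda_l$ that are linearly independent over $\Qq$. The functions $P_l(s)+s^4e^{\lambda_ls}$ are algebraically independent, so they define a Zariski dense arc with the given jet.

It therefore suffices to show that the open subset of $J$ on which $\alpha\alpha''$ and $\alpha\alpha'''$ are independent is nonempty, since we can then intersect $J'$ with it. Suppose that it is empty. By the first paragraph, there is a Zariski dense real arc through some $F$ with $\beta\notin\Rr F$. Put $L:=\alpha\alpha''=-(\alpha')^2$. Then $L(0)\neq0$ by the Hodge index theorem. Differentiating $\alpha^2=0$ three times gives $\alpha\alpha'''=-3\alpha'\alpha''$, so $L'=\frac23\alpha\alpha'''$ is proportional to $L$. Hence $L(s)$ is a nonzero multiple of $L(0)=2F\tau$ for small $s$.

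Since $\alpha(s)L(s)=0$, we obtain $r(D)\cdot r(\tau)=0$ for all $D\in\Sigma$. The class $\tau$ lies in the span of $\Sigma$, so the nonzero class $r(\tau)$ is isotropic. By the Hodge index theorem, $r(F_1)\in\Rr\,r(\tau)$ for all $f_1\in\Pp$. This contradicts \eqref{eq: rank}.
\end{proof}

For the rest of this section we fix an admissible arc at $f$.

\begin{lem}\label{lem: beta flat}
The class $\beta$ is flat.
\end{lem}
\begin{proof}
Write $\beta=\eta+v$ with $\eta$ flat and $v$ vertical. Let $W$ be a fiber component. The class
$$\alpha(s)|_W=s\beta|_W+O(s^2)$$
is isotropic, hence so is $\beta|_W$. If $\beta|_W\neq0$, the two classes have $H$-degrees of the same sign for small $s>0$. In either case $\alpha(s)\beta W\geq0$ for small $s>0$. For each fiber,
$$\sum m_W\,\alpha(s)\beta W=\alpha(s)\beta F=0,$$
so every term vanishes. Thus $\alpha(s)v^2=\alpha(s)\beta v=0$. By density, $Dv^2=0$ for all $D\in\Sigma$.

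Let $f_1\in\Pp\setminus\{f\}$. On a general fiber of $f_1$, the classes $v$ and $F$ are isotropic and orthogonal, and $F$ is nonzero. Hence $F_1(v-\lambda_1F)=0$ for some $\lambda_1\in\Rr$. If $FF_1F_2\neq0$, then computing $F_1F_2v$ in two ways gives $\lambda_2=\lambda_1$. By \eqref{eq: rank} and the irreducibility of $\Sigma$, the lines spanned by such $F_2$ are dense in $\Sigma$. So $D(v-\lambda_1F)=0$ for every $D$ in the span of $\Sigma$. Taking $D=\beta$ gives $v^2=0$, and hence $v\in\Rr F$.
\end{proof}

\begin{lem}\label{lem: elliptic}
There are an elliptic curve $E$ over $k$, a surjective homomorphism $y:A\to E$, and $x\in E^\vee(k)_\Qq$ such that $\vartheta(x)$ is ample and $\beta=[y^\vee x]$.
\end{lem}
\begin{proof}
\noindent\textbf{Step 1.} We first find a pencil $g$ on $Y_k$ with $\beta\in N_g$.

Write $\beta=[p]$ with $p$ rational. The rational nef class $\vartheta(p)$ is the pullback of an ample class under a quotient $y:A\to E$ with connected kernel, where for now $E$ is an abelian variety. By Poincar\'e reducibility, choose $\sigma\in\Hom(E,A)_\Qq$ with $y\sigma=1$, and put $x:=\sigma^\vee p$. By \eqref{eq: functorial}, $\vartheta(x)$ is ample and
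$$\vartheta(p-y^\vee x)=(1-\sigma y)^*\vartheta(p)=0.$$
So $[p-y^\vee x]$ has square zero, and it vanishes by the Hodge index theorem. Thus $\beta=[y^\vee x]$. It remains to prove that $\dim E=1$.

By \eqref{eq: theta} and \eqref{eq: expansion}, $\theta(\beta)=r(\tau)\neq0$. Multiplying the last equation of \eqref{eq: expansion} by $F$ gives $\theta(\beta)^2=0$. Hence the image of $y\circ a$ is a curve. Let $g:Y_k\to\Gamma$ be the Stein factorization of $y\circ a$. Then $\beta\in N_g$, and $\theta(\beta)$ spans $r(N_g)$.

\medskip

\noindent\textbf{Step 2.} Next we use the equations of order three and four.

By Lemma \ref{lem: flat}, we may write $\tau=\tau_0+\mu$ with $\tau_0\in N_g$ and $\mu$ flat. Lemma \ref{lem: surface} and the equation $F\gamma=-\beta\tau_0-\beta\mu$ give
\begin{equation}\label{eq: gamma}
r(\gamma)\in2\theta(\beta,\mu)+\Rr\,\theta(\beta).
\end{equation}
Multiply the last two equations of \eqref{eq: expansion} by $\mu$. We have $F\mu=0$ and $\tau_0^2\mu=\mu^3=0$. Using \eqref{eq: theta} and \eqref{eq: gamma}, we obtain
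\begin{equation}\label{eq: hessian}
\theta(\beta)\cdot\theta(\beta,\mu)=0,\qquad\theta(\beta)\cdot\theta(\mu)+2\,\theta(\beta,\mu)^2=0.
\end{equation}
Together with $\theta(\beta)^2=0$, this says that $\theta(\beta+t\mu)^2=O(t^3)$. On the other hand, \eqref{eq: squares} gives
$$\theta(\beta+t\mu)^2=\sum_{j,l}\big\|(\omega_j+t\nu_j)\wedge(\omega_l+t\nu_l)\big\|^2,$$
where $\|\Omega\|^2=\int_Y\Omega\wedge\bar\Omega\wedge H^{n-3}$ is positive definite on holomorphic two-forms. Therefore
\begin{equation}\label{eq: wedge}
\omega_j\wedge\nu_l=\omega_l\wedge\nu_j\qquad\text{for all }j,l.
\end{equation}

\noindent\textbf{Step 3.} Suppose that $\dim E\geq2$.

Specialize $g$ and $E$ to the general fiber $Y$. The $\omega_l$ span the space of one-forms pulled back from $E$, so we may assume that $\omega_1$ and $\omega_2$ are independent. Take a small disk in the base of $g$ over which $g$ is smooth, with coordinate $z$ and fibers $Z_z$. Over it, $\omega_l=h_l(z)\,dz$. By \eqref{eq: wedge},
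$$h_j(z)\,[\nu_l|_{Z_z}]=h_l(z)\,[\nu_j|_{Z_z}]\quad\text{in }H^1(Z_z,\Cc).$$
The $\nu_l$ are closed, so the classes $[\nu_l|_{Z_z}]$ do not depend on $z$. As $h_1$ and $h_2$ are independent, we get $[\nu_1|_{Z_z}]=0$, and then $[\nu_l|_{Z_z}]=0$ for all $l$. Hence $\theta(\beta)\cdot\theta(\mu)=0$. Now \eqref{eq: hessian} and the Hodge index theorem give $\theta(\beta,\mu)\in\Rr\,\theta(\beta)$. By \eqref{eq: gamma}, $r(\gamma)\in\Rr\,r(\tau)$, which contradicts admissibility.
\end{proof}

Put $U:=\Hom(A,E)_\Rr$. Choose flat representatives $\eta_u$ of the classes $[u^\vee x]$, depending linearly on $u\in U$. By \eqref{eq: functorial},
\begin{equation}\label{eq: rank one}
\theta(\eta_u)=[\,i\omega_u\wedge\bar\omega_u\,],
\end{equation}
where $\omega_u$ is the pullback to $Y$, under $u\circ a$, of a fixed invariant one-form on the elliptic curve. The map $u\mapsto\omega_u$ is $\Rr$-linear and injective. So $\theta(\eta_u)$ is isotropic, and it has positive $H$-degree for $u\neq0$. For $D\in N_\Cc$, define a symmetric bilinear form on $U$ by
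$$Q_D(u,u'):=\theta(\eta_u,\eta_{u'})\cdot r(D).$$
The next theorem passes from the tangent vector $\beta$ to all of $\Sigma$.

\begin{thm}\label{thm: degenerate}
We have $\det Q_D=0$ for every $D\in\Sigma$.
\end{thm}
\begin{proof}
\noindent\textbf{Step 1.} We construct a linear map $w:K\to U$ such that
\begin{equation}\label{eq: projection}
b\,\eta_u=\eta_{w(b)}\eta_u\qquad(b\in K,\ u\in U).
\end{equation}
Write $b=[p]$ modulo $V$, and fix an ample class $\Lambda_0$ on $A^\vee$. Choose $w\in U$ such that $p-w^\vee x$ is $\Lambda_0$-orthogonal to the space $\{u^\vee x\mid u\in U\}$. This space is stable under $\End(A^\vee)$, so by (H1) the orthogonality holds for every $\Lambda$. Lemma \ref{lem: theta} now gives \eqref{eq: projection}. Since $\eta_u^2\neq0$ for $u\neq0$, the element $w=w(b)$ is unique, hence linear in $b$. Note that $w(F)=0$ and $w(\beta)=y$.

\medskip

\noindent\textbf{Step 2.} We lift $\theta(\eta_u)$ to $N$.

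Fix a complement $M$ of $K$ in $N$, and Euclidean norms on $N$ and $U$. Below, $c$ denotes various constants that depend only on the fixed data.

Write $\vartheta(x)=h[O]$, where $O$ is the origin of $E$. By the theorem of the cube, $u\mapsto h\,(u\circ a)^*\mathcal O_E(O)$ is a quadratic map from $\Hom(A,E)$ to $\Pic(Y_k)_\Qq$. Compose it with $\Pic(Y_k)_\Qq\to N/V$ and a linear section $N/V\to N$. This gives a quadratic map $u\mapsto\tau_u$ from $U$ to $N$, with $r(\tau_u)=\theta(\eta_u)$.

For integral $u\neq0$, Lemma \ref{lem: surface}, applied to the Stein factorization of $u\circ a$, shows that $\tau_u\eta_u\in\Rr\,\eta_u^2$. By homogeneity and continuity, $\tau_u\eta_u=\kappa(u)\eta_u^2$ on the unit sphere of $U$, with $\kappa$ continuous. Write $\tau_u=m_u+b_u$ with $m_u\in M$ and $b_u\in K$. For $|u|=1$, we deduce from \eqref{eq: projection} that
\begin{equation}\label{eq: lift}
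m_u\eta_u=\eta_u\eta_{u'},\qquad\text{where }u':=\kappa(u)u-w(b_u)\text{ satisfies }|u'|\leq c.
\end{equation}
Using this identity twice gives $m_u^2\eta_u=m_u\eta_u\eta_{u'}=\eta_u\eta_{u'}^2=0$.

\medskip

\noindent\textbf{Step 3.} We show that if $\xi\in M$ and $r(\xi)$ is isotropic, then
\begin{equation}\label{eq: estimate}
|\xi^2\eta_u|\leq c\,|\xi|\,\|Q_\xi(u,\cdot)\|\qquad(u\in U).
\end{equation}
We may assume that $|u|=1$. Choose $\lambda\in\Rr$ such that $\zeta:=\xi-\lambda m_u$ satisfies $r(\zeta)\cdot r(H)=0$. Then $|\lambda|\leq c|\xi|$. The map $r$ is injective on $M$, and the Hodge index form is negative definite on $r(H)^\perp$. Since $r(\xi)$ and $r(m_u)$ are isotropic, we get
$$|\zeta|^2\leq-c\,r(\zeta)^2=2c\lambda\,Q_\xi(u,u).$$
By Step 2,
$$\xi^2\eta_u=\zeta^2\eta_u+2\lambda\,\xi m_u\eta_u-\lambda^2m_u^2\eta_u=\zeta^2\eta_u-4\lambda\,Q_\xi(u,u').$$
Both terms on the right are bounded as required in \eqref{eq: estimate}.

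\medskip

\noindent\textbf{Step 4.} We apply the estimate to the arc.

Write $\alpha(s)=b+\xi$ with $b\in K$ and $\xi\in M$. Then $Q_{\alpha(s)}=Q_\xi$, and $r(\xi)$ is isotropic. Since $F,\beta\in K$,
$$\xi=O(s^2),\qquad w(b)=sy+O(s^2).$$
By \eqref{eq: projection} and \eqref{eq: theta}, $b^2\eta_u=0$ and $b\xi\eta_u=-2Q_\xi(w(b),u)$. So $\alpha(s)^2\eta_u=0$ becomes
$$4\,Q_\xi(w(b),u)=\xi^2\eta_u.$$
If $Q_\xi$ were nondegenerate, we could choose $u$ so that $Q_\xi(u,\cdot)$ is the scalar product with $w(b)$. Then \eqref{eq: estimate} would give $|w(b)|\leq c|\xi|$, which is false for small $s\neq0$. Hence $\det Q_{\alpha(s)}=0$ for small $s$. The theorem follows because the arc is Zariski dense.
\end{proof}

\section{The irreducible case}\label{sec: irreducible}

We now prove Theorem \ref{thm: irreducible}. First we compare two pencils to show that the elliptic curve can be taken isotrivial. Then we show that almost every member of $\Pp$ is given by a map to that curve.

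\begin{lem}\label{lem: isotrivial}
There is an admissible arc at some $f\in\Pp$ for which the curve $E$ of Lemma \ref{lem: elliptic} has constant $j$-invariant.
\end{lem}
\begin{proof}
Choose an admissible arc at some $f_0\in\Pp$, and denote the associated objects by $Y_0$, $r_0$, $U_0$ and $Q^0$. Consider the jets for which $Q^0_\alpha$ has the largest rank attained on $\Sigma$, and $r_0(\alpha)$ and $r_0(\alpha')$ are independent. They form an open subset of $J$. It is nonempty because $r_0(\Sigma)$ is not contained in a line. By Lemma \ref{lem: arcs}, it contains the jet of an admissible arc $\alpha(s)=F+s\beta+\cdots$ at some $f:X\to C$. Let $E,y,x$ be attached to this arc, and suppose that $j(E)$ is not constant.

By Theorem \ref{thm: degenerate}, the kernel of $Q^0_{\alpha(s)}$ has constant positive dimension near $s=0$. Choose a real analytic family $u(s)\in U_0\setminus\{0\}$ in this kernel. The isotropic classes $r_0(\alpha(s))$ and $[i\omega_{u(s)}\wedge\bar\omega_{u(s)}]$ on $Y_0$ are nonzero and orthogonal. Hence
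$$r_0(\alpha(s))=\lambda(s)\,[\,i\omega_{u(s)}\wedge\bar\omega_{u(s)}\,],$$
with $\lambda$ analytic and $\lambda(0)\neq0$. Put $\omega:=\omega_{u(0)}$ and $\omega':=\omega_{u'(0)}$. Differentiating gives
\begin{equation}\label{eq: derivative}
r_0(\beta)\in\Rr\,r_0(F)+\lambda(0)\,[\,i\omega\wedge\bar\omega'+i\omega'\wedge\bar\omega\,].
\end{equation}
Let $Y_0\to\Gamma\to C$ be the Stein factorization of $f|_{Y_0}$. The class $[i\omega\wedge\bar\omega]$ is proportional to $r_0(F)$, so $\omega$ vanishes on the general fibers over $\Gamma$. Thus $\omega$ is pulled back from $\Gamma$.

Let $\mathcal E\to\Gamma$ be a smooth projective model of $E\times_k\Cc(\Gamma)$. The map $y\circ a$ induces a $\Gamma$-morphism $\psi:\tilde Y\to\mathcal E$ from a smooth projective modification $\tilde Y$ of $Y_0$. Since $\beta=[y^\vee x]$, we have $\beta|_{\tilde Y}=\psi^*D+v$, where $D$ has degree zero on the fibers of $\mathcal E$ and $v$ is vertical over $\Gamma$. The form $\omega$ vanishes on the components of $v$. Therefore
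$$\int_{Y_0}\beta\wedge\omega\wedge\bar\omega'\wedge H^{n-3}=\int_{\mathcal E}D\wedge\omega\wedge\psi_*(\bar\omega'\wedge H^{n-3}).$$
As $j(E)$ is not constant, $H^1(\mathcal E,\Cc)=H^1(\Gamma,\Cc)$. The product of the last two factors on the right is thus a multiple of the fiber class, and the integral is zero.

We also have $r_0(\beta)\cdot r_0(F)=0$, since $F\beta=0$. So \eqref{eq: derivative} gives $r_0(\beta)^2=0$. By the Hodge index theorem $r_0(\beta)\in\Rr\,r_0(F)$, contrary to the choice of the jet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: irreducible}]
Take $f$ and $E$ as in Lemma \ref{lem: isotrivial}. Then $E$ is the twist of a complex elliptic curve $E_0$ by a connected Galois cover $C'\to C$ with group $G\subset\Aut(E_0,0)$. Let $X'$ be a $G$-equivariant projective resolution of $X\times_CC'$. Every $k$-morphism $Y_k\to E$ induces a $G$-equivariant morphism $X'\to E_0$. We use the same letters for classes on $X$ and for their pullbacks to $X'$.

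\medskip

\noindent\textbf{Step 1.} We define $\Sigma_0$.

For $f_1:X\to C_1$ in $\Pp\setminus\{f\}$, let $g_1:Y_k\to\Gamma_1$ be the Stein factorization of $Y_k\to C_1\times_\Cc k$. The geometric generic fiber of $f$ has only finitely many pencils of genus $\geq2$ \cite{HS83}. So $\Gamma_1$ has genus $\leq1$ unless $r(F_1)$ lies on one of finitely many lines.

Let $\Sigma_0$ be the intersection of $\Sigma$ with the union of the following linear spaces:
\begin{itemize}
\item $K_\Cc$ and the preimages under $r$ of those lines;
\item the spaces $\{D\mid WW'D=0\}$ which do not contain $\Sigma$, where $W$ and $W'$ are distinct components of a fiber of $X'\to C'$.
\end{itemize}
Products on $X'$ are formed with an ample class of $X'$. These spaces are finite in number, and by \eqref{eq: rank} none contains $\Sigma$. Hence $\Sigma_0\neq\Sigma$. In Steps 2 and 3 we fix $f_1\in\Pp$ with $F_1\notin\Sigma_0$.

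\medskip

\noindent\textbf{Step 2.} We attach to $f_1$ an equivariant morphism $\psi_1:X'\to E_0$.

The form $Q_{F_1}$ is rational, and it is degenerate by Theorem \ref{thm: degenerate}. So $Q_{F_1}(u,u)=0$ for some nonzero $u\in\Hom(A,E)$. This means that $u\circ a$ contracts the general fibers of $g_1$. Hence $u\circ a$ factors through a finite morphism $\Gamma_1\to E$. Thus $\Gamma_1$ has genus one, and pullback $\Pic(E)_\Qq\to\Pic(\Gamma_1)_\Qq$ is surjective.

On $Y_k$, a positive multiple of a fiber of $f_1$ is therefore linearly equivalent to $(u\circ a)^*\big((P)+(e-1)(O)\big)$ for some $P\in E(k)$ and $e\geq1$. The pullback of $(O)$ under $z\mapsto ez-P$ is linearly equivalent to $e\big((P)+(e-1)(O)\big)$. Let $\psi_1:X'\to E_0$ be induced by $e(u\circ a)-P$, and let $D_1$ be the pullback of a point under $\psi_1$. Then
$$D_1=\lambda F_1+v,$$
where $\lambda>0$ and $v$ is vertical over $C'$.

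\medskip

\noindent\textbf{Step 3.} We show that $\psi_1$ defines $f_1$.

Since $D_1^2=F_1^2=0$, we have $v^2=-2\lambda D_1F_1$ and $v^2F_1=0$. Apply \eqref{eq: zariski} on $X'$. As $F_1$ is nef, $WW'F_1=0$ whenever $c_W\neq c_{W'}$. Since $F_1\notin\Sigma_0$, each such functional $WW'$ vanishes on $\Sigma$. Applying \eqref{eq: zariski} again, we find
$$D_1F_1D=0\qquad\text{for all }D\in\Sigma.$$

Take $f_2$ as in \eqref{eq: rank}, and let $Y_1$ be a component of a general fiber of $X'\to C_1$. On $Y_1$, the isotropic class $D_1$ is orthogonal to the independent isotropic classes $F$ and $F_2$. So $D_1|_{Y_1}\equiv0$, and $\psi_1$ is constant on $Y_1$. The group $G$ permutes the components of this fiber transitively. Hence the rational map $X\dashrightarrow E_0/G$ induced by $\psi_1$ factors through $f_1$. It is nonconstant, so it is a morphism with Stein factorization $f_1$.

\medskip

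\noindent\textbf{Step 4.} We construct $\varphi$.

Modulo constants, the morphisms of Step 2 lie in the finitely generated group $\Hom(\Alb X',E_0)$. Choose among them $\psi_1,\dots,\psi_m$, attached to $f_1,\dots,f_m$, whose $\Qq$-span contains all of them. They induce a rational map $\varphi:X\dashrightarrow E_0^m/G$. By Step 3, its composition with the finite morphism $E_0^m/G\to(E_0/G)^m$ is a morphism. Since $X$ is normal, $\varphi$ is a morphism. It has the same Stein factorization as $(f_1,\dots,f_m)$.

Let $\psi$ be attached to any $f'\in\Pp$ with class outside $\Sigma_0$. Up to a constant, a positive multiple of $\psi$ equals $\ell(\psi_1,\dots,\psi_m)$ for an integral linear form $\ell$. The latter morphism is equivariant and has the same Stein factorization as $\psi$. By the end of Step 3, $f'$ is the Stein factorization of $\bar\ell\circ\varphi$.

Finally, the classes of these $f'$ span the same space as $\Sigma$. So a curve contracted by $\varphi$ is contracted by every member of $\Pp$, and the Stein factorization of $\varphi$ is $X\to X_\Pp$.
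\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: main}]
First let $X$ be smooth and projective. We prove the statement for the members of an arbitrary set $\Pp$ of pencils. We require in addition that each $\pi_i$ and each $\varphi_j$ have Stein factorization $X\to X_{\mathcal Q}$ for some $\mathcal Q\subset\Pp$.

We use Noetherian induction on $\Sigma(\Pp)$. Each irreducible component of $\Sigma(\Pp)$ equals $\Sigma(\mathcal Q)$, where $\mathcal Q$ consists of the members of $\Pp$ whose classes lie on that component. So we may assume that $\Sigma(\Pp)$ is irreducible. If $\dim X_\Pp\leq2$, the single morphism $X\to X_\Pp$ suffices. Otherwise, Theorem \ref{thm: irreducible} handles the pencils with class outside $\Sigma_0$, and the induction hypothesis handles the rest.

In general, let $\Pp$ be the set of all pencils on $X$, which we may assume to be nonempty. By Lemma \ref{lem: XP}, we can regard $\Pp$ as a set of pencils on a projective resolution $\tilde X$ of $X_\Pp$. We have $\tilde X_{\mathcal Q}=X_{\mathcal Q}$ for every $\mathcal Q\subset\Pp$. So the morphisms found on $\tilde X$ induce the required morphisms on $X$.
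\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: independent}]
At most two of the given pencils factor through each $\pi_i$, so at least one $\varphi_j$ occurs in Theorem \ref{thm: main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: dynamics}]
The morphism $g$ is finite, and $g^*$ is invertible on $N^1(X)_\Cc$. For a pencil $f$, the Stein factorization of $f\circ g$ is a pencil with class proportional to $g^*F$. The Zariski closure of $\bigcup_{j\geq0}\Cc\,(g^j)^*F$ is mapped into itself by $g^*$, hence onto itself. After replacing $g$ by an iterate, we may choose a component $\Sigma$ of this closure with $g^*\Sigma=\Sigma$.

Let $\Pp$ be the set of pencils with class in $\Sigma$. Then $\Sigma(\Pp)=\Sigma$, and $g$ descends to $X_\Pp$. Since $g$ is primitive, $\dim X_\Pp=n$. Theorem \ref{thm: irreducible} gives a morphism $\varphi:X\to E^m/G$ which is generically finite onto its image.

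Let $\Delta$ be the union of the finitely many prime divisors that $\varphi$ contracts to points. These are the prime divisors on which all classes in $\Sigma$ are numerically trivial. Hence $g^{-1}(\Delta)\subset\Delta$, and $g$ maps $X^\circ:=X\setminus\Delta$ into itself. The group $G$ acts freely on $E^m$ outside a finite set. By purity of the branch locus, $E^m\to E^m/G$ therefore induces a $G$-torsor $T$ over $X^\circ$.

The group $H^1(X^\circ,G)$ is finite, so some $(g^j)^*T$ is periodic under $g^*$. An iterate of $g$ then lifts to a connected component of $(g^j)^*T$. Let $X'$ be a smooth projective model of this component, and let $G'\subset G$ be its stabilizer. Then $X$ is birational to $X'/G'$, and $X'$ has a $G'$-equivariant map to $E^m$ which is generically finite onto its image. In particular, $\kappa(X')\geq0$.

Suppose that $\kappa(X')>0$. A dominant rational self-map acts with finite order on the base of the Iitaka fibration \cite[Theorem A]{NZ09}. So an iterate of the lift fixes a nonconstant rational function on $X'$. The coefficients of its minimal polynomial over $\Cc(X)$ are fixed by an iterate of $g$, and they are not all constant. This contradicts primitivity.

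Hence $\kappa(X')=0$. Since $X'$ has maximal Albanese dimension, it is birational to $A:=\Alb X'$ by \cite{Kaw81}. The induced morphism $A\to E^m$ is finite and $G'$-equivariant. So $A$ is isogenous to $E^n$, and $G'$ acts by scalars on $\operatorname{Lie}A$. The lift is a rational self-map of $A$, and is therefore affine.
\end{proof}

\section{Examples and discussions}

\begin{rem}
Theorem \ref{thm: main} cannot be stated with surfaces alone. On $E^3/G$, each point of $\mathbb P^2(\Qq)$ defines a linear pencil. Three of these factor through a common surface only if the three points are collinear, and $\mathbb P^2(\Qq)$ is not a finite union of lines. The group $G$ is also needed: for $G\neq1$, the variety $E^3/G$ has no nonconstant morphism to an elliptic curve.

Nor can one require $\varphi_j$ to be surjective. A smooth ample threefold in $E^4$ inherits all the linear pencils of $E^4$.
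\end{rem}

\begin{rem}
Oguiso and Truong \cite{OT15} constructed primitive automorphisms on resolutions of $E^3/G$, where $j(E)=0$ and $G$ has order $3$ or $6$. One of these threefolds is Calabi--Yau and the other is rational, and both have pencils. By Theorem \ref{thm: dynamics}, an example of dimension $\geq3$ that is not birational to a torus quotient has no morphism onto a curve.
\end{rem}

\begin{rem}
Our proof gives no bound on the number of morphisms in Theorem \ref{thm: main}, because it uses Noetherian induction. Characteristic zero is used in Lemmas \ref{lem: elliptic} and \ref{lem: isotrivial}, through the periods of holomorphic one-forms. We do not know the correct statement in positive characteristic.
\end{rem}

\end{document}
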